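\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\A}{{\bf A}}
\newcommand{\ii}{{\bf i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{{\cal K}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cO}{{\cal O}}
\newcommand{\CPb}{\overline{\C P}{}^2}

\title{\bf Embedded Surfaces, Immersed Spheres and Sharp\\
Structure Equations for Donaldson Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Much of what is known about the shape of Donaldson invariants comes from relations that surfaces impose on them. Let $X$ be a closed oriented smooth 4-manifold with $b_1=0$ and $b_+>1$ odd. For each $w\in H^2(X,\Z)$ the invariants form a linear function
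$$
D_w:\A(X)={\rm Sym}^*(H_0(X)\oplus H_2(X))\to\C .
$$
We write $x$ for the class of a point.

\begin{defn}
The {\em order of finite type} of $X$ is the least $r$ such that $D_w((x^2-4)^rz)=0$ for all $z\in\A(X)$. If $r\le1$, then $X$ has {\em simple type}.
\end{defn}

Kronheimer and Mrowka \cite{KM1}, and Fintushel and Stern \cite{FS1}, described the invariants of manifolds of simple type. It is not known whether every $X$ has simple type. Without that assumption, Fintushel and Stern proved the blowup formula \cite{FS2}. Wieczorek \cite{W} then studied an immersed sphere $\alpha$ with $p$ positive double points, self-intersection $a$, and $w\cdot\alpha$ odd. He obtained $p+1$ structure equations for $D_w((x^2-4)^r\exp(t\alpha))$, with various $r$. For $a\ge0$ he deduced that the order of finite type is at most $[(2p+2-a)/4]$.

Mu\~noz \cite{M2,M4} extended the structure theorem of \cite{KM1} to all $X$. In his theory each basic class $K$ has an order $o(K)\ge1$, and the largest of these is the order of finite type of $X$. (We recall the definition in Section~4. His $d(K)$ is $2o(K)-2$.) The strongest known bound is the following.

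\begin{theorem}[Mu\~noz \cite{M3}]\label{munoz}
Let $\alpha$ be represented by an embedded surface of genus $p\ge1$ and self-intersection $a$. Suppose that $a>0$, or that $a=0$ and $\alpha$ is an odd class. Then every basic class satisfies
$$|K\cdot\alpha|+a+4(o(K)-1)\le 2p-2 .$$
\end{theorem}

An immersed sphere with $p$ positive double points gives an embedded surface of genus $p$ in the same class: blow up the negative double points and smooth the positive ones. So Theorem~\ref{munoz} contains Wieczorek's bound. For surfaces of {\em negative} square, Ozsv\'ath and Szab\'o found relations in Seiberg--Witten and Heegaard Floer theory \cite{OS1,OS2}, extending those of \cite{FS3} for immersed spheres. We know of no counterpart for Donaldson invariants and embedded surfaces of positive genus, even for simple type.

In this paper we find the structure equation for a surface of any genus and any self-intersection, with no condition on $w$. For negative squares we show that no relation is missing.

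Let $B$ and $S$ be the functions of the blowup formula, and put $\Delta=S'B-SB'$. Given $a=-n\in\Z$ and $\eps\in\Z/2$, define
$$
\Theta_i=\begin{cases}S^iB^{n-i}&\text{if }0\le i\le n,\ \ i\equiv\eps \pmod 2,\\
\Delta S^iB^{n-2-i}&\text{if }0\le i\le n-2,\ \ i\not\equiv\eps\pmod 2.\end{cases}
$$
The number $\nu$ of these functions is $n$ if $n>0$, is $1$ if $n=\eps=0$, and is $0$ otherwise. With $\ii=\sqrt{-1}$, put
$$
E_k^+(t,x)=\exp\big(aT(x)t^2+k\lambda(x)t\big),\qquad E_k^-(t,x)=E_k^+(\ii t,-x),
$$
where $T=\frac12+\cdots$ and $\lambda=1+\cdots$ are the power series in $x-2$ given by Lemma~\ref{theta}. Our main result is:

\begin{theorem}\label{main}
Let $\alpha$ be represented by a connected embedded surface of genus $p$, or by an immersed sphere with $p$ positive double points and any number of negative ones. Let $a=\alpha\cdot\alpha$ and $\eps=w\cdot\alpha \bmod 2$. Define
$$
r(k)=\max\left(0,\left[\frac{2p+2-a-|k|}{4}\right]\right),
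$$
$$
\cK=\{k\equiv a \!\!\pmod 2:\ |k|\le 2p-2-a\}\setminus\{a+2i:\ 0\le i<\nu\}.
$$
There are polynomials $c_i$ and $b_k^\pm$ in $x$ and $\alpha$, depending only on $p,a,\eps$, such that for every product $z$ of copies of $x$ and classes perpendicular to $\alpha$,
\begin{gather}
D_w(\exp(t\alpha)z)=D_w\Big(z\sum_i c_i\Theta_i+z\sum_{k\in\cK}\big(b_k^+E_k^++b_k^-E_k^-\big)\Big),\label{eq1}\\
D_w\big((x\mp2)^{r(k)}\,b_k^\pm z\big)=0\qquad(k\in\cK).\label{eq2}
\end{gather}
In (\ref{eq1}), $E_k^\pm$ stands for its Taylor polynomial of degree $r(k)-1$ in $x\mp2$.
\end{theorem}

Let $\cR\subset\C[x,\alpha]$ be the $\C[x]$-module generated by the relations (\ref{eq1}) and (\ref{eq2}). The theorem also holds for $b_+=1$, in a chamber adjacent to an isotropic class that is odd for $w$ and perpendicular to $\alpha$ and $z$. In that generality it cannot be improved.

\begin{theorem}\label{sharp}
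Suppose that $a<0$, or that $a=0$ and $\eps=1$. Let $f\in\C[x,\alpha]$ lie outside $\cR$. Then there is a rational surface containing an immersed sphere with the given $p,a,\eps$, together with such a chamber and a class $z$, for which $D_w(\cR z)=0$ but $D_w(fz)\ne0$.
\end{theorem}

For basic classes, Theorem~\ref{main} extends Theorem~\ref{munoz} to every self-intersection.

\begin{theorem}\label{adj}
Let $\alpha$ be as in Theorem~\ref{main}, and let $K$ be a basic class with $j=\frac12(K\cdot\alpha+a)\ge0$. Then either
$$K\cdot\alpha+a+4(o(K)-1)\le 2p-2,$$
or $K+2\alpha$ is a basic class of order $o(K)+j$.
\end{theorem}

In particular, if $X$ has simple type, then its Kronheimer--Mrowka basic classes satisfy $|K\cdot\alpha|+a\le2p-2$ for every embedded surface of genus $p\ge1$, whatever the sign of $a$. We also obtain a better bound on the order of finite type for surfaces with multiple points (Theorem~\ref{multiple}). For a sphere of square zero with one $m$-fold point it is about half the bound given by Theorem~\ref{munoz}.

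In the range of Theorem~\ref{munoz}, our Theorem~\ref{main} is a reformulation of \cite{M3,M4}. The new cases are reduced to square zero by Floer's exact triangle. The proof of the Heegaard Floer relation in \cite{OS2} also uses a surgery sequence.

We do not prove the simple type conjecture. The examples of Theorem~\ref{sharp} have $b_+=1$, and they show that, in its range, any further relation must tell $b_+>1$ from $b_+=1$. We claim no sharpness when $a>0$ or when $a=\eps=0$.

\section{The structure equations in the presence of a cut}

In this section we fix notation and state the gauge-theoretic result that we need. Its proof is in the Appendix.

Give $x$ degree 2 and surface classes degree 1. Then $D_w$ vanishes outside one residue class of degrees modulo 4. Put $R=\C[x]$ and $P=R[\alpha]$. The dual space $R^*$ is an $R$-module by $(g\beta)(f)=\beta(gf)$. For $z$ perpendicular to $\alpha$ we study the series
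\begin{equation}\label{series}
F(t)\in R^*[[t]],\qquad F(t)(f)=D_w\big(f(x)\exp(t\alpha)z\big).
\end{equation}

Let $\sigma$ and $\sigma_3$ be the Weierstrass functions with $g_2=4(x^2/3-1)$ and $g_3=(8x^3-36x)/27$, where $\sigma_3$ belongs to the root $-x/3$. Then
$$B=\exp(-t^2x/6)\,\sigma_3(t),\qquad S=\exp(-t^2x/6)\,\sigma(t).$$
If $e$ is an exceptional class, and $w$ and $z$ come from $X$, the blowup formula \cite{FS2} reads
$$D_w(\exp(te)z)=D_w(Bz),\qquad D_{w+e}(\exp(te)z)=\pm D_w(Sz).$$
Overall signs will play no role. Blowing up points of the surface therefore has the following effects.
\begin{itemize}
\item One point, with $w$ unchanged: $(F,a,\eps)$ becomes $(FB,a-1,\eps)$.
\item One point, with $w+e$: it becomes $(FS,a-1,\eps+1)$.
\item Two points, with $w+e_1$ and $z(e_1-e_2)$: it becomes $(F\Delta,a-2,\eps+1)$.
\end{itemize}
We have $B=1+O(t)$, $S=t+O(t^2)$ and $\Theta_i=t^i+O(t^{i+1})$. Also
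\begin{equation}\label{sym}
B(\ii t,-x)=B(t,x),\qquad S(\ii t,-x)=\ii S(t,x).
\end{equation}
The quotient $Q=S/B$ satisfies $(Q')^2=1-xQ^2+Q^4$; see \cite[Section 3]{W}.

\begin{defn}
Let $\Sigma\subset X$ be a connected embedded surface. A {\em cut} is a connected embedded surface $C$, disjoint from $\Sigma$, with $C\cdot C=0$ and $w\cdot C$ odd. When a cut is given we allow $b_+=1$, and then $D_w$ is taken in the chamber adjacent to $C$.
\end{defn}

The relations in the Floer homology of $\Sigma\times S^1$, found by Mu\~noz \cite{M1}, involve the following polynomials in $P$. For $\kappa=\pm1$ let $\eta_0=1$, $\eta_1=\alpha$ and
\begin{equation}\label{rec}
\eta_{s+1}=\alpha\eta_s-s^2\big(x-2\kappa(-1)^s\big)\eta_{s-1}.
\end{equation}
Put $J_p^\kappa=(\eta_p,\eta_{p+1})$ and $J_p=J_p^+\cap J_p^-$. Note that $\eta_s\in J_p^\kappa$ for all $s\ge p$.

\begin{theorem}\label{floer}
Let $b_1(X)=0$. Let $\Sigma$ be an embedded surface of genus $p$ in the class $\alpha$, let $C$ be a cut, and let $z$ be perpendicular to $\alpha$ and $C$. Then $F$ takes values in the submodule $N\subset R^*$ killed by some power of $x^2-4$.

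If $a=-n\le0$ and $n+\eps$ is odd, then there are $\gamma_i\in N$ and an $R$-linear map $\ell:P/J_p\to N$ such that
$$F=\sum_{i=0}^{n-1}\gamma_i\Theta_i+S^n\,\ell(\exp(t\alpha)).$$
\end{theorem}

\begin{note}
We have $J_1=(\alpha,x^2-4)$. So for a torus of square $-1$ with $w\cdot\alpha$ even, the theorem says that $D_w(\exp(t\alpha)z)=D_w((B+\alpha S)z)$ and $D_w((x^2-4)\alpha z)=0$.
\end{note}

\section{Auxiliary lemmas}

Theorem~\ref{floer} allows us to work near $x=\pm2$, where the elliptic curve degenerates. By (\ref{sym}) it is enough to treat $x=2$. The following expansions are also the basis of \cite{GZ,M4}.

\begin{lemma}\label{theta}
There are convergent power series $q,\lambda,T,\mu_B,\mu_S$ in $x-2$ such that, with $\zeta=\exp(\lambda t)$,
\begin{align*}
B&=\mu_B\exp(-Tt^2)\sum_{k\ {\rm odd}}q^{(k^2-1)/8}\zeta^k,\\
S&=\mu_S\exp(-Tt^2)\sum_{k\ {\rm odd}}(-1)^{(k-1)/2}q^{(k^2-1)/8}\zeta^k .
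\end{align*}
At $x=2$ the series $q$ has a simple zero, $\lambda=1$, and $T=\mu_B=\mu_S=\frac12$.
\end{lemma}

\begin{proof}
These are the classical expressions for $\sigma_3$ and $\sigma$ as theta functions \cite[Chapter 21]{WW}. Here $\pi\ii/\lambda$ is the period that stays finite at $x=2$, and $\wp$ takes the value $-x/3$ at half of this period. At $x=2$ the formulas become $B=\exp(-t^2/2)\cosh t$ and $S=\exp(-t^2/2)\sinh t$. The discriminant is
$$16(x^2-4)=g_2^3-27g_3^2=(2\lambda)^{12}\,q\prod_{m\ge1}(1-q^m)^{24},$$
so $q=(x-2)/64+\cdots$.
\end{proof}

Give $B$, $S$ and $\Delta$ the {\em levels} $1,1,2$ and the {\em parities} $0,1,1$. Both add under products. The substitution $\zeta\mapsto q^{1/2}\zeta$ multiplies the two sums in Lemma~\ref{theta} by $q^{-1/2}\zeta^{-2}$ and $-q^{-1/2}\zeta^{-2}$ respectively. Also $\Delta=B^2(S/B)'$. Hence a product $\Theta$ of level $l$ and parity $\eps'$ has the form
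\begin{equation}\label{quasi}
\Theta=\exp(-lTt^2)\sum_{m\equiv l}\theta_m\zeta^m,\qquad \theta_{2i+l}=(-1)^{\eps'}q^i\,\theta_{2i-l}\quad(i\in\Z).
\end{equation}
The $\theta_m$ lie in $\C[[q]]$, and only finitely many are nonzero modulo any power of $q$. At $x=2$ we have $\Delta=\exp(-t^2)$. Therefore:
\begin{equation}\label{unit}
\text{modulo any power of $q$, \ $\exp(2Tt^2)\Delta$ is an invertible Laurent polynomial in $\zeta^2$.}
\end{equation}

For the rest of this section $N$ is an $R$-module killed by a power of $x-2$. The powers of $\zeta$ are linearly independent over $N$, since the differences of their eigenvalues $k\lambda$ under $d/dt$ are units. Write $j_\pm=\max(\pm j,0)$ and
$$\rho(j)=\max\left(0,\left[\frac{p+1-|j|}{2}\right]\right).$$

\begin{defn}
A series $F\in N[[t]]$ is {\em finite of square $a$} if
$$F=\exp(aTt^2)\sum_{k\equiv a\,(2)}\beta_k\zeta^k$$
with finitely many nonzero $\beta_k\in N$. Given $\eps$, put
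$$\delta_j(F)=q^{j_-}\beta_{2j-a}-(-1)^\eps q^{j_+}\beta_{2j+a}\qquad(j\in\Z).$$
We say that $F$ has {\em type} $(p,a,\eps)$ if moreover $q^{\rho(j)}\delta_j(F)=0$ for all $j$.
\end{defn}

It helps to collect the $\delta_j$ into one map. Let $\cO=\C[[u,v]]$, with maximal ideal $\mathfrak m$. Set $q=uv$, and for $j\ge0$ set $y_j=u^j$ and $y_{-j}=v^j$. Every element of $\cO$ is uniquely a sum $\sum f_j(q)y_j$. It lies in $\mathfrak m^p$ exactly when $q^{\rho(j)}$ divides $f_j$ for all $j$. Define $\delta_F:\cO\to N$ by $\delta_F(\sum f_jy_j)=\sum f_j\delta_j(F)$. The type condition is then $\delta_F(\mathfrak m^p)=0$.

\begin{lemma}\label{product}
Let $F$ be finite of square $a$, and let $\Theta$ be as in (\ref{quasi}). Form $\delta_F$ with parity $\eps$ and $\delta_{F\Theta}$ with parity $\eps+\eps'$. There is an element $\Theta^\flat\in\cO$ such that
$$\delta_{F\Theta}(h)=\delta_F(\Theta^\flat h)\qquad(h\in\cO).$$
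So if $F$ has type $(p,a,\eps)$, then $F\Theta$ has type $(p,a-l,\eps+\eps')$. If $\Theta$ has no factor $\Delta$, then $\Theta^\flat$ is a unit and the converse holds.
\end{lemma}

\begin{proof}
By (\ref{quasi}) there are $d_i\in\C[[q]]$ with $\theta_{2i+l}=q^{i_+}d_i$ and $(-1)^{\eps'}\theta_{2i-l}=q^{i_-}d_i$. The coefficient of $\zeta^k$ in $F\Theta$ is $\sum_m\theta_m\beta_{k-m}$. Hence
\begin{align*}
\delta_j(F\Theta)&=\sum_id_i\left(q^{j_-+i_+}\beta_{2(j-i)-a}-(-1)^\eps q^{j_++i_-}\beta_{2(j-i)+a}\right)\\
&=\sum_id_i\,q^{(|i|+|j|-|j-i|)/2}\,\delta_{j-i}(F).
\end{align*}
Since $y_{-i}y_j=q^{(|i|+|j|-|j-i|)/2}y_{j-i}$, we may take $\Theta^\flat=\sum d_iy_{-i}$. For a product of $B$'s and $S$'s we have $d_0=\theta_l\equiv2^{-l}$ modulo $q$, so $\Theta^\flat$ is a unit.
\end{proof}

Constants have type $(0,0,0)$. So $\gamma\Theta_i$ has type $(0,a,\eps)$ for every $\gamma\in N$.

\begin{lemma}\label{normal}
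A series $F\in N[[t]]$ has type $(p,a,\eps)$ if and only if
$$F=\sum_i\gamma_i\Theta_i+\sum_{k\in\cK}\beta_kE_k^+\qquad\text{with }\gamma_i,\beta_k\in N\text{ and }q^{r(k)}\beta_k=0.$$
The functions $\Theta_i(t,2)$ and $E_k^+(t,2)$, $k\in\cK$, are linearly independent.
\end{lemma}

\begin{proof}
We may assume that $F$ is finite of square $a$. If $k\ge0$ and $j=(k+a)/2\ge0$, then
\begin{equation}\label{dj}
\delta_j=\beta_k\pm q^j\beta_{k+2a}\qquad\text{and}\qquad\rho(j)=r(k).
\end{equation}
Replacing every $\beta_k$ by $\beta_{-k}$ changes $\delta_j$ to $\pm\delta_{-j}$. This gives the corresponding formula for $k\le0$.

Let $a>0$. If $F$ has type $(p,a,\eps)$, then (\ref{dj}) and descending induction on $|k|$ give $q^{r(k)}\beta_k=0$. The converse holds because $r(2j\pm a)\le\rho(j)$.

Let $a=0$. Then $\delta_j=\pm(1-(-1)^\eps q^{|j|})\beta_{2j}$. The factor is a unit unless $j=\eps=0$. In that case it is zero, and $\beta_0$ is the coefficient of $\Theta_0=1$.

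Let $a=-n<0$. Consider the $n\times n$ matrix of coefficients of $\zeta^k$, for $-n\le k<n$ and $k\equiv n$, in the functions $\Theta_i$. Modulo $q$, (\ref{quasi}) gives $\theta_k=0$ for $|k|>n$ and $\theta_n=\pm\theta_{-n}$. So a combination of the $\Theta_i(t,2)$ with these $n$ coefficients zero vanishes identically. The $\Theta_i(t,2)$ have distinct orders at $t=0$, so the matrix is invertible over $\C[[q]]$. This also proves the last assertion, which is clear for $a\ge0$.

After subtracting a combination of the $\Theta_i$, we may assume that $\beta_k=0$ for $-n\le k<n$. Take $k\ge n$ and $j=(k-n)/2$. Either $\beta_{k-2n}=0$, or $j\ge n$ and $r(k-2n)\le r(k)+j$. By (\ref{dj}) and ascending induction, the conditions $q^{\rho(j)}\delta_j=0$ for $j\ge0$ are equivalent to the conditions $q^{r(k)}\beta_k=0$ for $k\ge n$. The indices $j<0$ and $k<-n$ are matched in the same way.
\end{proof}

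The decomposition in the next lemma goes back to \cite{M1,M3}. We give a direct proof, because we need the exact eigenvalues on the whole ring. The $\eta_s$ are, up to normalization, the Stieltjes--Carlitz polynomials \cite{Ca}, and the proof uses their generating function.

\begin{lemma}\label{ring}
The ring $P/J_p$ is killed by a power of $x^2-4$, and $J_p^++J_p^-=P$. Its summand $A_p$ at $x=2$ contains orthogonal idempotents $\omega_j$ with sum $1$ such that
$$\alpha\omega_j=2j\lambda\omega_j,\qquad q^{\rho(j)}\omega_j=0.$$
In particular $\exp(t\alpha)=\sum\omega_j\zeta^{2j}\in A_p[[t]]$ has type $(p,0,1)$.
\end{lemma}

\begin{proof}
Fix $\kappa$. By (\ref{rec}), $J_s^\kappa/J_{s+1}^\kappa$ is generated by $\eta_s$ and killed by $x+2\kappa(-1)^s$. This gives the first assertion. Put
$$
\varphi_s=\frac{Q^s\,(1+\kappa(-1)^sQ^2)}{s!\,(Q')^{s+1}}=\frac{(BS)^s\,(B^2+\kappa(-1)^sS^2)}{s!\,\Delta^{s+1}},\qquad \varphi_{-1}=0.
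$$
Using $(Q')^2=1-xQ^2+Q^4$ and $Q''=2Q^3-xQ$, differentiation gives
$$\varphi_s'=\varphi_{s-1}+(s+1)^2\big(x+2\kappa(-1)^s\big)\varphi_{s+1}.$$
Together with (\ref{rec}), this shows that $\Phi=\sum\eta_s\varphi_s$ satisfies $\Phi'=\alpha\Phi$ and $\Phi(0)=1$. Hence
\begin{equation}\label{gen}
\exp(t\alpha)=\sum_{s\ge0}\eta_s\varphi_s .
\end{equation}

Let $A$ be the summand of $P/J_p^\kappa$ at $x=2$. In $A$ the sum (\ref{gen}) stops at $s=p-1$. By (\ref{unit}) it is a Laurent polynomial $\sum\omega_j\zeta^{2j}$. Setting $t=0$ gives $\sum\omega_j=1$, and differentiating gives $\alpha\omega_j=2j\lambda\omega_j$. So the $\omega_j$ are orthogonal idempotents, and $\omega_jA$ is a quotient of $\C[[q]]$.

To bound its dimension, filter it by the ideals $J_s^\kappa$, $s<p$. The $s$-th quotient is spanned by $\eta_s\omega_j$, and it vanishes unless $\kappa(-1)^s=-1$. Assume that $\kappa(-1)^s=-1$. At $x=2$ we have $Q=\tanh t$, so $\varphi_m$ is a multiple of
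$$\sinh^m2t\ \ \text{ if } m\equiv s,\qquad\quad \sinh^m2t\,\cosh2t\ \ \text{ if } m\not\equiv s\pmod 2.$$
In the $s$-th quotient, $\sum_j\eta_s\omega_j\exp(2jt)=\sum_{m\le s}\eta_s\eta_m\varphi_m$. So $\eta_s\omega_j$ vanishes there unless $|j|\le s$ and $j\equiv s\pmod 2$. The number of such $s<p$ is $\rho(j)$. Thus $q^{\rho(j)}\omega_j=0$, and $\omega_j=0$ unless $(-1)^j=-\kappa$.

It follows that $J_p^+$ and $J_p^-$ have no common zero with $x=2$. The substitution $(x,\alpha)\mapsto(-x,\ii\alpha)$ interchanges the two ideals, so they have none with $x=-2$. Hence $P/J_p=P/J_p^+\oplus P/J_p^-$, and the lemma follows.
\end{proof}

\section{The structure equation for surfaces and immersed spheres}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
As explained in the Introduction, we may assume that $\alpha$ is represented by an embedded surface $\Sigma$ of genus $p$. The blowups used for this do not change $D_w$ on $\A(X)$. The proof has three steps:
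\begin{enumerate}
\item We construct the universal polynomials.
\item We prove the equations when there is a cut.
\item We remove the cut.
\end{enumerate}

\noindent{\bf Step 1.} Let
$$M=R^\nu\oplus\bigoplus_{k\in\cK}\Big(R/(x-2)^{r(k)}\oplus R/(x+2)^{r(k)}\Big).$$
Define an $R$-linear map $\pi:P\to M$ by applying $f(x,d/dt)$ to the functions $\Theta_i$, $E_k^+$, $E_k^-$ and setting $t=0$.

This map is onto modulo $x-c$ for every $c\in\C$. For $c\ne\pm2$ this holds because the $\Theta_i$ have distinct orders at $t=0$. For $c=\pm2$ it follows from Lemma~\ref{normal} and (\ref{sym}). Since $M$ is finitely generated, $\pi$ is onto.

Choose $c_i$ and $b_k^\pm$ to be preimages of the standard generators of $M$. The relations (\ref{eq1}) and (\ref{eq2}) lie in $\ker\pi$. They generate it, since modulo them $P$ is generated by the $c_i$ and $b_k^\pm$, subject to the defining relations of $M$. Thus $\cR=\ker\pi$, and we must show that $D_w(\cR z)=0$.

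\medskip
\noindent{\bf Step 2.} Suppose that $C$ is a cut and that $z$ is homogeneous and perpendicular to $\alpha$ and $C$. Here $b_+=1$ is allowed. By Theorem~\ref{floer} we can write $F=F^++F^-$, where $F^\pm$ is killed by a power of $x\mp2$. We claim that $F^+$ has type $(p,a,\eps)$.

If $a\le0$ and $a+\eps$ is odd, this follows from Theorem~\ref{floer} and Lemmas~\ref{ring} and~\ref{product}. In general, choose $l\ge|a|$ with $a+\eps+l$ odd. Blowing up $2l$ or $l$ points of $\Sigma$ brings us to the case just treated. So
$$F^+\Delta^l\ \text{ has type }(p,a-2l,\eps+l),\qquad F^+B^l\ \text{ has type }(p,a-l,\eps).$$
The first statement and (\ref{unit}) show that $F^+$ is finite of square $a$. The second statement and Lemma~\ref{product} then prove the claim.

By Lemma~\ref{normal}, $F^+$ is a combination of the $\Theta_i$ and the $E_k^+$, with the coefficient of $E_k^+$ killed by $(x-2)^{r(k)}$. The substitution $(t,x)\mapsto(\ii t,-x)$ multiplies each $\Theta_i$ by a constant and takes $E_k^+$ to $E_k^-$. By the congruence on degrees, it takes $F^+$ to a nonzero multiple of $F^-$. So $F^-$ has the corresponding form, and $f(x,d/dt)F$ vanishes at $t=0$ for all $f\in\ker\pi$. That is, $D_w(\cR z)=0$.

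\medskip
\noindent{\bf Step 3.} Now let $b_+\ge3$. Then $\alpha^\perp$ contains a rational positive definite plane. Take an integral class $h_0$ in this plane with $h_0\cdot h_0\ge2$. Since $h_0\cdot\alpha=0$, we can represent $h_0$ by a connected surface disjoint from $\Sigma$. Blow up $h_0\cdot h_0$ points on it, and let $C$ be the proper transform.

If $w\cdot C$ is odd, then $C$ is a cut. Otherwise replace $w$ by $w+e_1$ and $z$ by $z(e_1-e_2)$. This changes the invariants only by a sign, and $e_1-e_2$ is perpendicular to $\alpha$ and $C$. In either case Step 2 gives
$$D_w(fx^sh^m)=0\qquad\text{for } f\in\cR \text{ and } h\in\alpha^\perp\cap h_0^\perp .$$
The left side is a polynomial in $h\in\alpha^\perp$. As $h_0$ varies, it vanishes on infinitely many distinct hyperplanes. So it vanishes identically, and polarization finishes the proof.
\end{proof}

We turn to basic classes. If $a\neq0$, then $\alpha$, $\alpha^\perp$ and $x$ generate $\A(X)$. Taking $a>0$, we see that $X$ has finite type. Let $G(h)$ be the part at $x=2$ of the $R^*$-valued series $f\mapsto D_w(f(x)\exp h)$, for $h\in H_2(X)$. For each integral $\alpha$ with $a\ne0$, Theorem~\ref{main} shows that $\exp(-T\,h\cdot h)G(h)$ is killed by a finite product of distinct operators $\partial_\alpha-k\lambda$ with $k\equiv a\pmod2$. Hence
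\begin{equation}\label{str}
G(h)=\exp(T\,h\cdot h)\sum_K\beta_K\exp(\lambda K\cdot h),
\end{equation}
a finite sum over characteristic classes $K$ modulo torsion. This is the expansion of Mu\~noz \cite{M4}. A class $K$ is {\em basic} if $\beta_K\ne0$, and $o(K)$ is the least $m$ with $q^m\beta_K=0$. By Lemma~\ref{theta}, in a blowup we have
\begin{equation}\label{bl}
\beta_{K+\sum(2l_i+1)e_i}=\Big(\prod_i\mu_B\,q^{l_i(l_i+1)/2}\Big)\beta_K .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{adj}]
We show that for every characteristic $K$ with $j=\frac12(K\cdot\alpha+a)\ge0$,
\begin{equation}\label{rel}
q^{\rho(j)}\big(\beta_K-(-1)^\eps q^j\beta_{K+2\alpha}\big)=0 .
\end{equation}
Let $a\ne0$, and put $h=t\alpha+h'$ in (\ref{str}), with $h'\in\alpha^\perp$. By Theorem~\ref{main} and Lemma~\ref{normal}, the coefficient of $\exp(T\,h'\cdot h'+\lambda K\cdot h')$ is a series of type $(p,a,\eps)$. Its coefficients at $\zeta^{2j-a}$ and $\zeta^{2j+a}$ are $\beta_K$ and $\beta_{K+2\alpha}$. This gives (\ref{rel}). If $a=0$, blow up once, apply (\ref{rel}) to $\alpha-e$ and $K+e$, and use (\ref{bl}).

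For a basic class $K$, the inequality in the theorem is equivalent to $o(K)\le\rho(j)$. If it fails, then the two terms of (\ref{rel}) are nonzero and equal. Comparing their orders gives $o(K+2\alpha)=o(K)+j$.
\end{proof}

\begin{cor}
Let $\alpha$ be as in Theorem~\ref{main}, and let $K$ be a basic class. Then
$$|K\cdot\alpha|+a+4(o(K)-1)\le2p-2$$
in each of the following cases:
\begin{enumerate}
\item $o(K)$ is maximal and $|K\cdot\alpha|+a>0$;
\item $X$ has simple type and $p\ge1$;
\item $a\ge0$ and $\alpha$ is not torsion.
\end{enumerate}
\end{cor}

\begin{proof}
Orient $\alpha$ so that $K\cdot\alpha\ge0$. In case 1 the second alternative of Theorem~\ref{adj} is impossible. Case 2 follows, since its inequality is trivial when $|K\cdot\alpha|+a\le0$. In case 3, if the inequality fails for $K$, then $K+2\alpha$ is basic and the inequality fails for it too. Repeating this gives infinitely many basic classes.
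\end{proof}

Since the proper transform of a singular surface may have negative square, we also gain something when $a\ge0$.

\begin{theorem}\label{multiple}
Let $\alpha$ be a non-torsion class with $a\ge0$. Suppose that it is represented by an immersed surface of genus $g$ whose singular points are modelled on $m_1,\dots,m_s$ complex lines through the origin of $\C^2$. If integers $l_i\ge0$ satisfy
$$\sum_i m_il_i\ \ge\ g+\sum_i\binom{m_i}{2}-\left[\frac{a+1}{2}\right],$$
then the order of finite type of $X$ is at most $L=\sum_il_i(l_i+1)/2$.
\end{theorem}

\begin{proof}
Let $K$ be characteristic, and orient $\alpha$ so that $K\cdot\alpha\ge0$. Then $j=\frac12(K\cdot\alpha+a)\ge[(a+1)/2]$. The proper transform $\hat\alpha=\alpha-\sum m_ie_i$ is an embedded surface of genus $g$. For $\hat K=K+\sum(2l_i+1)e_i$ we have
$$\tfrac12(\hat K\cdot\hat\alpha+\hat\alpha\cdot\hat\alpha)=j+\sum_i\Big(m_il_i-\binom{m_i}{2}\Big)\ge g .$$
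So (\ref{rel}) holds for $\hat K$ and $\hat\alpha$ with $\rho=0$. By (\ref{bl}) it reads $q^L\beta_K=\pm q^{L+j}\beta_{K+2\alpha}$. The same applies to $K+2\alpha$, $K+4\alpha$, and so on. Only finitely many of these classes are basic, so $q^L\beta_K=0$.
\end{proof}

For a sphere of square zero with a single $m$-fold point we may take $l=[m/2]$. The bound is then about $m^2/8$, while smoothing the sphere and using Theorem~\ref{munoz} gives about $m^2/4$. For $m=3$ we get simple type, where Theorem~\ref{munoz} allows order 2.

\section{Sharpness of the structure equation}

For $h\ge1$, let $X_h$ be the double cover of $\C P^1\times\C P^1$ branched along the curve
$$p_0(s)+p_1(s)y+p_2(s)y^2=0$$
of bidegree $(2h+2,2)$. We take $p_0$ with $h$ double roots and two simple roots, and $p_1,p_2$ generic. Then the curve is smooth.

Projection to $s$ is a ruling, so $X_h$ is rational. Projection to $y$ is a fibration whose general fibre $C$ has genus $h$. The fibre over $y=0$ is an immersed sphere with $h$ positive double points. A component of a singular fibre of the ruling is a section of this fibration. Let $w$ be dual to such a section, and use $C$ as the cut. By Theorem~\ref{floer}, the invariant $D^{X_h}_w$, restricted to polynomials in $x$ and $\alpha=[C]$, factors through $P/J_h$.

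\begin{lemma}\label{order}
Let $|j|<h$ and $j\equiv h-1\pmod2$. Define $\beta\in R^*$ by $\beta(f)=D_w^{X_h}(f\omega_j)$. The least power of $q$ that kills $\beta$ is $q^{(h+1-|j|)/2}$.
\end{lemma}

\begin{proof}
Pull $X_h$ and $w$ back by a double cover of the $y$-line branched at two regular values. The result is the fibre sum of two copies of $X_h$ along $C$. It is a double cover of $\C P^1\times\C P^1$ branched in bidegree $(2h+2,4)$, so it is the elliptic surface $E=E(h+1)$ \cite[Section 7.3]{GS}. Its elliptic fibre $\tau$ has $\tau\cdot C=2$.

The surface $E$ has simple type, and its basic classes are the $j\tau$ with $|j|<h$ and $j\equiv h-1\pmod 2$ \cite{KM1,FS4}. Hence $D_w^E(\omega_j)\ne0$ for these $j$.

Let $X^\circ$ be the complement of a neighbourhood of $C$ in $X_h$. Since $b_1(X^\circ)=0$, its relative invariant is killed by $H_1(C)$. By (F4) of the Appendix, it equals the relative invariant of $C\times D^2$ with an insertion $\xi$ such that $\bar\xi\in J_{h-1}$. Replace one copy of $X^\circ$ in $E$ by $C\times D^2$ with this insertion. Up to a nonzero constant we obtain
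$$D_w^{X_h}(\bar\xi\omega_j)=D_w^E(\omega_j)\ne0 .$$

Let $d_h=\dim\omega_jA_h$. The element $\bar\xi\omega_j$ is nonzero in $A_h$ and zero in $A_{h-1}$, so $d_h>d_{h-1}$. Starting from $h=|j|+1$ and increasing $h$ by two, we get $d_h\ge(h+1-|j|)/2$. Lemma~\ref{ring} gives the opposite inequality. It follows that $d_{h-1}=d_h-1$, and that $\bar\xi\omega_j$ is a scalar multiple of $q^{d_h-1}\omega_j$. Therefore $q^{d_h-1}\beta\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
All our examples will have $C$ as a cut. So they satisfy $D_w(\cR z)=0$, by Step 2 of Section~4. A positive double point can be added to an immersed sphere by a local kink, so we may use spheres with fewer than $p$ of them.

The submodule of $R^*$ killed by $(x-2)^m$ is cyclic, and any element not killed by $(x-2)^{m-1}$ generates it. Also, $z$ may be any polynomial in $x$ and $[C]$. Thus Lemma~\ref{order} and the blowup formula realize the following series as the series (\ref{series}) of an example.

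\begin{enumerate}
\item {\em The series $\beta\zeta^{2j}$ with $q^{\rho(j)}\beta=0$, for $a=0$ and $\eps=1$.} Use the nodal fibre of $X_h$, where $h\in\{p,p-1\}$ and $h\equiv j+1\pmod 2$. For $|j|<p$ we then have $(h+1-|j|)/2=\rho(j)$.
\item {\em The series in item 1 multiplied by $\Theta$, for $a=-n<0$.} Here $\Theta=B^n$ if $\eps=1$, and $\Theta=SB^{n-1}$ if $\eps=0$. Blow up $n$ points of the nodal fibre.
\item {\em The series $\gamma\Theta_i$ for $a=-n<0$, with any $\gamma\in R^*$ killed by a power of $x-2$.} Use the sphere $e_1+\dots+e_n$ in $X_h\#n\CPb$, with $h$ large and odd, and apply Lemma~\ref{order} with $j=0$. Each $\Theta_i$ arises by adding suitable $e_m$ to $w$ and, if it contains $\Delta$, multiplying $z$ by $e_1-e_2$.
\end{enumerate}

We claim that every $R^*$-valued series $F$ of type $(p,a,\eps)$ is a sum of these. For $a=0$ this is Lemma~\ref{normal}. For $a<0$, take $\Theta$ as in item 2, so that $\Theta^\flat$ is a unit. A series $F_0=\sum\beta_{2j}\zeta^{2j}$ has $\delta_j(F_0)=(1+q^{|j|})\beta_{2j}$ for parity 1. So we can choose $F_0$ with
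$$\delta_{F_0}(h')=\delta_F\big((\Theta^\flat)^{-1}h'\big)\qquad(h'\in\cO).$$
Then $F_0$ has type $(p,0,1)$, so it is a sum of series from item 1. By Lemma~\ref{product}, $F-F_0\Theta$ has type $(0,a,\eps)$. By Lemma~\ref{normal} it is a sum of series from item 3. This proves the claim.

Now let $f\notin\cR$. Some linear form on $M$ is nonzero on $\pi(f)$ and is killed by a power of $x-2$ or of $x+2$. In the first case its series has type $(p,a,\eps)$, by Lemma~\ref{normal}. It is therefore a sum of the series above, and one of the examples has $D_w(fz)\ne0$. The second case follows by the substitution $(t,x)\mapsto(\ii t,-x)$, together with the change of $z$ that multiplies its part of degree $d$ by $\ii^d$.
\end{proof}

\appendix
\section{Appendix: The proof of Theorem~\ref{floer}}

\subsection{Review of instanton Floer homology}

A bundle over a connected 3-manifold $Y$ is {\em admissible} if $w$ is odd on some closed oriented surface. It then has a finite-dimensional, $\Z/8$-graded Floer homology $I(Y)$ over $\C$. A cobordism $W$ with a bundle that is admissible on the ends, together with an element
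$$\xi\in\A(W)={\rm Sym}^*(H_0(W)\oplus H_2(W))\otimes\Lambda^*H_1(W),$$
gives a map $W(\xi)$. These maps compose. For a closed manifold split along such a $Y$ they compute $D_w$; see \cite{D}, \cite[Section 7]{KM2} and \cite[Proposition 4]{M1}. We ignore nonzero constant factors that do not depend on $\xi$. We use four known results.

\medskip
\noindent{\bf (F1) Floer's exact triangle} (\cite{BD}, \cite[Theorem 2.1 and Section 3]{Sc}). Let $W'$ be the cobordism given by a 2-handle along a null-homologous framed knot. Let $W''$ be given by a further 2-handle along a meridian with framing $-1$, and let $e$ be the resulting exceptional sphere. Suppose that a bundle on $W'\cup W''$ is odd on $e$ and admissible on the three 3-manifolds. Then $\ker W''(1)={\rm im}\,W'(1)$.

Both parities on the capped Seifert surface are allowed. One passes between them by adding a meridian to the curve that defines the surgery triad in \cite{Sc}.

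\medskip
\noindent{\bf (F2) Surgery on a loop} (\cite[Chapter 7]{D}, \cite[Section 9]{Sc}). If $W_\gamma$ is obtained from $W$ by surgery on a loop $\gamma$, with the bundle trivial on the new $D^2\times S^2$, then $W_\gamma(1)=W(\gamma)$.

\medskip
\noindent{\bf (F3) The blowup formula} \cite{FS2}. The formulas of Section~2 hold for cobordism maps. Their proof is local near the exceptional spheres; see \cite[Section 5.1]{BS} for its transfer to cobordisms.

\medskip
\noindent{\bf (F4) The ring of a surface} \cite{M1}. Let $\Sigma$ have genus $p$, and let $w\cdot\Sigma$ be odd. Let $\phi:\A(\Sigma)\to I(\Sigma\times S^1)$ be the relative invariant of $\Sigma\times D^2$. Write $\bar\xi\in P$ for the reduction of $\xi$ modulo $H_1(\Sigma)$. Then:
\begin{itemize}
\item[(a)] $\phi$ is onto, and $x^2-4$ acts nilpotently on $I(\Sigma\times S^1)$.
\item[(b)] Every element of $J_p$ is $\bar\xi$ for some $\xi\in\ker\phi$.
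\item[(c)] If $\gamma\xi\in\ker\phi$ for some nonzero $\gamma\in H_1(\Sigma)$, then $\bar\xi\in J_{p-1}$.
\end{itemize}

Here is how to read these from \cite{M1}. For $p=0$ the Floer group is zero. For $p\ge1$, Mu\~noz shows that $\A(\Sigma)$ maps onto the $\Z/4$-graded Floer group with kernel $\bigoplus_k\Lambda^k_0\otimes{\cal J}_{p-k}$. Here $\Lambda_0^k$ is the primitive part of $\Lambda^kH_1(\Sigma)$, and ${\cal J}_s$ is an ideal of polynomials in $x$, $\alpha$ and the symplectic form. Setting the symplectic form to zero turns ${\cal J}_s$ into $J_s^+$; his generators are $2\alpha$ and $-4x$.

The $\Z/8$-graded group is the sum of two copies of his, and on the second copy $(x,\alpha)$ act as $(-x,\ii\alpha)$ \cite[Section 7]{KM2}. By Lemma~\ref{ring} the two copies have disjoint spectra. This gives (a) and (b). For (c), take the terms of $\gamma\xi$ that are linear in $H_1(\Sigma)$.

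\subsection{Division by $S$}

Fix a surface $C$ with $w\cdot C$ odd, and put $Y=C\times S^1$ and $V=I(Y)$. For $n\ge0$, let $U_n$ be the disc bundle of Euler number $-n$ over the surface $\Sigma$ of genus $p$. Give it a bundle with $w\cdot\Sigma\equiv n+1\pmod2$. The boundary connected sum
$$W_n=(Y\times[0,1])\,\natural\,U_n$$
is a cobordism from $Y$ to $Y\#\partial U_n$. The summand $Y$ makes all bundles below admissible.

Call a linear form $\psi$ on $I(Y\#\partial U_n)$ {\em reduced} if $\psi\circ W_n(\gamma\xi)=0$ for all $\gamma\in H_1(\Sigma)$ and $\xi\in\A(\Sigma)$. Put
$$F_\psi(t)=\psi\circ W_n(\exp(t\alpha))\in V^*[[t]].$$
The space $V^*$ is an $R$-module, and inserting $x$ in $W_n$ agrees with its action on $V$.

\begin{lemma}\label{span}
Let $H$ be the cobordism from $Y$ to $Y\#m(S^1\times S^2)$ given by $m$ 1-handles. The Floer homology of its outgoing end is spanned by the images of the maps $H(\xi)$, where $\xi$ runs over the exterior algebra on the $m$ new loops.
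\end{lemma}

\begin{proof}
By induction it is enough to treat $m=1$, for an arbitrary admissible $Y$. Apply (F1) to the unknot with framing $0$. Then $W'$ is obtained from $H$ by surgery on the new loop $\gamma$, so $W'(1)=H(\gamma)$ by (F2). The handle of $W''$ cancels the 1-handle, so $W''(1)H(1)$ is an isomorphism. Hence the middle group is the sum of the image of $H(1)$ and $\ker W''(1)$. By exactness, this kernel is the image of $H(\gamma)$.
\end{proof}

\begin{lemma}\label{divide}
Let $n\ge1$, and let $\psi$ be reduced with $F_\psi(0)=0$. Then there is a reduced form $\psi'$ on $I(Y\#\partial U_{n-1})$ such that $F_\psi=S\,F_{\psi'}$.
\end{lemma}

\begin{proof}
The cobordism $W_n$ consists of $2p$ 1-handles, followed by a 2-handle cobordism $W'$ along a null-homologous knot with framing $-n$. By hypothesis $\psi\circ W_n(\xi)=0$ for all $\xi\in\Lambda^*H_1(\Sigma)$. So Lemma~\ref{span} gives $\psi\circ W'(1)=0$. By (F1), $\psi=\psi'\circ W''(1)$ for some $\psi'$.

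Blowing down the meridian shows that $W_n\cup W''=W_{n-1}\#\CPb$. The class of the zero section of $U_n$ becomes that of $U_{n-1}$ plus $\pm e$. Since $w\cdot e$ is odd, the bundle on $U_{n-1}$ has the required parity. By (F3), up to sign,
$$\psi\circ W_n(\xi\exp(t\alpha))=S\cdot\psi'\circ W_{n-1}(\xi\exp(t\alpha))\qquad(\xi\in\Lambda^*H_1(\Sigma)).$$
Taking $\xi=1$ gives the formula. Multiplication by $S=t+\cdots$ is injective on $V^*[[t]]$, so taking $\xi$ of positive degree shows that $\psi'$ is reduced.
\end{proof}

\begin{lemma}\label{model}
Let $n\ge1$ and $c\in V^*$. There is a reduced $\psi$ with $F_\psi=c\,\Theta_0$, where $\Theta_0=B^n$ for $n$ odd and $\Theta_0=\Delta B^{n-2}$ for $n$ even.
\end{lemma}

\begin{proof}
In $(Y\times[0,1])\#n\CPb$, represent $e_1+\dots+e_n$ by a sphere with $p$ trivial handles. Join a neighbourhood of this surface to a collar of the incoming end. This embeds $W_n$, and the complement is a cobordism $Z$ from $Y\#\partial U_n$ to $Y$.

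For $n$ odd, take $w$ even on all the $e_i$, and put $\psi=c\circ Z(1)$. For $n$ even, take $w$ odd on $e_1$ only, and put $\psi=c\circ Z(e_1-e_2)$. The form $\psi$ is reduced, because $H_1(\Sigma)$ maps to zero in $W_n\cup Z$. Its series is given, up to sign, by (F3).
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{floer}}

We first show that for every reduced $\psi$,
\begin{equation}\label{last}
F_\psi=\sum_{i=0}^{n-1}\gamma_i\Theta_i+S^n\,\ell(\exp(t\alpha)),
\end{equation}
with $\gamma_i\in V^*$ and an $R$-linear map $\ell:P/J_p\to V^*$.

Let $n=0$, and put $\ell(f)=\psi\circ W_0(f)$. The piece $U_0=\Sigma\times D^2$ has admissible boundary, so $W_0(\xi)$ depends only on $\phi(\xi)$. Since $\psi$ is reduced, (F4)(b) shows that $\ell$ vanishes on $J_p$.

Let $n\ge1$. By Lemma~\ref{model} we can subtract from $\psi$ a reduced form with series $F_\psi(0)\Theta_0$. Lemma~\ref{divide} then gives
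$$F_\psi=F_\psi(0)\Theta_0+S\,F_{\psi'} .$$
Multiplication by $S$ takes the function $\Theta_i$ for $(n-1,\eps+1)$ to the function $\Theta_{i+1}$ for $(n,\eps)$. So (\ref{last}) follows by induction.

Now let $X$, $\Sigma$, $C$ and $z$ be as in the theorem. Splitting $X$ along $Y=C\times S^1$ and applying (F4)(a) to $C$ proves the first assertion.

For the second, join the neighbourhoods of $C$ and $\Sigma$ along an arc. This gives
$$X=(C\times D^2)\cup W_n\cup X'.$$
The classes in $z$ are perpendicular to both surfaces, so they come from $X'$. Let $\psi=X'(z)$. The class of $C$ is not torsion and $b_1(X)=0$, so $H_1(W_n\cup X';\C)=0$. Hence $\psi$ is reduced.

Let $v_0\in V$ be the relative invariant of $C\times D^2$. The $R$-linear map $V^*\to R^*$ that sends $c$ to the form $f\mapsto c(f(x)v_0)$ takes $F_\psi$ to $F$. Applying it to (\ref{last}) proves the theorem. \qed

\end{document}
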